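# Capture and reflection of slow solitons for the cubic NLS equation on a star graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the collision of a slow soliton of mass $m$ with an attractive $\delta$ vertex of strength $\alpha<0$, for the focusing cubic Schrödinger equation on a star graph with $N\ge2$ edges. Set $m^*=4|\alpha|/N$ and $m^{**}=4|\alpha|/(N-2)$. If $m^*<m<m^{**}$, the soliton is captured: a mass of nearly $m-m^*$, or more, stays near the vertex forever. If $m<m^*$ or $m>m^{**}$, the soliton is reflected. No smallness of $\alpha$ is assumed. For $N=2$ this proves the dichotomy observed numerically by Goodman, Holmes and Weinstein. The main step shows that a soliton arriving with zero speed must radiate.

## 1. Introduction

Let $\mathcal G$ consist of $N\geq2$ half-lines joined at one vertex. Put $H^1=\bigoplus_jH^1(\mathbb R^+)$, and let $\mathcal E\subset H^1$ be the subspace of functions continuous at the vertex. We consider
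$$i\partial_t\Psi=H\Psi-|\Psi|^2\Psi,\tag{1.1}$$
where $H=-\partial_x^2$ with the vertex conditions
$$\psi_1(0)=\dots=\psi_N(0),\qquad \sum_j\psi_j'(0)=\alpha\psi_1(0),\qquad\alpha<0 .$$
For $N=2$ this is the line with an attractive $\delta$ potential. The flow is global in $\mathcal E$ and conserves
$$M[\Psi]=\|\Psi\|^2,\qquad E[\Psi]=\tfrac12\|\Psi'\|^2-\tfrac14\|\Psi\|_4^4+\tfrac\alpha2|\psi_1(0)|^2 .$$
The soliton of mass $m$ on the line is $\phi_m(x)=\sqrt2\,\kappa\operatorname{sech}\kappa x$ with $\kappa=m/4$. Its energy is $-m^3/96$.

Adami, Cacciapuoti, Finco and Noja [1] showed that energy minimization on $\mathcal G$ is a competition between a state bound to the vertex and a soliton running away along an edge. The bound state wins for $m\le m^*$, and it is orbitally stable at every mass [2]. We address the dynamical form of this competition: does the vertex retain a soliton that arrives from infinity?

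Fast solitons split according to the linear scattering matrix [3, 4, 5]. Slow solitons at a weak impurity on the line follow an effective Hamiltonian for a long but finite time [6]. Caliaro and Noja [7] proved that slow solitons are reflected when an energy threshold keeps them away from the vertex. Capture has been studied by formal and numerical methods [8, 9]. In particular, Goodman, Holmes and Weinstein [9] found on the line that slow solitons are trapped for $m>m^*$ and reflected for $m<m^*$. They also noted that in their finite-dimensional model recurrence eventually releases the soliton. Permanent capture thus depends on radiation, and we know of no earlier proof of this dichotomy.

We call $\Psi_0\in\mathcal E$ an *$\eta$-slow soliton of mass $m$* if, for some $0<v\le\eta$, $x_0>0$ and $\theta\in\mathbb R$,
$$\big\|\Psi_0-\big(e^{i\theta-ivx/2}\phi_m(x-x_0),0,\dots,0\big)\big\|_{H^1}\le\eta v .$$
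This covers, at early times, every solution asymptotic as $t\to-\infty$ to a free soliton of speed $v\in(0,\eta]$. Set
$$m^*=\frac{4|\alpha|}N,\qquad m^{**}=\frac{4|\alpha|}{N-2}\quad(m^{**}=\infty\text{ if }N=2),$$
and let $\|\cdot\|_{B(r)}$ be the $L^2$ norm on the ball of radius $r$ about the vertex.

**Theorem 1 (Capture).** *Let $m^*<m<m^{**}$. For every $\varepsilon>0$ there are $\eta,r>0$ such that the solution issued from any $\eta$-slow soliton of mass $m$ satisfies*
$$\liminf_{t\to+\infty}\|\Psi(t)\|^2_{B(r)}\ge m-m^*-\varepsilon .$$

**Theorem 2 (Reflection).** *Let $m<m^*$ or $m>m^{**}$. There are $\eta,C>0$ such that the solution issued from any $\eta$-slow soliton of mass $m$ satisfies*
$$\sup_{t\ge0}\sum_{j\ge2}\|\psi_j(t)\|_{H^1}\le Cv,\qquad \limsup_{t\to+\infty}\|\Psi(t)\|_{B(r)}\le Cv\quad\text{for every }r.$$

Thus the interval in Theorem 1 is sharp, and the existence of a ground state does not imply capture. We do not treat the two endpoint masses or other powers, and the proof gives no value for $\eta$.

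If capture fails, a compactness argument produces a solution that arrives with zero speed and never radiates. We identify its past with the Borel sum of a series in $1/t$, and we show that it must return to infinity. This removes the singularities of the Borel transform, which the vertex conditions do not allow.

Several tools are borrowed. On each edge we use the Zakharov–Shabat system [10] and, as in [11], its time part at $x=0$. No integrability of the vertex is needed. The spectral description of limit solutions is in the spirit of [12, 13]. The reduction to a threshold solution resembles [14], and the use of a Stokes phenomenon to detect radiation goes back to [15]. For Borel summation we follow [16], and the calculus of singularities in Section 6 is the simplest case of Écalle's alien derivative.

Section 2 collects the preliminaries. Section 3 describes a distant soliton and proves Theorem 2. Sections 4, 5 and 6 construct, identify and exclude the non-radiating solution. Section 7 proves Theorem 1.

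## 2. Preliminaries

### 2.1. Scaling and traces

Write $\Psi(t,x)=\sqrt2\,\kappa e^{i\kappa^2t}u(\kappa^2t,\kappa x)$, and rescale $v$ accordingly. Put $D=-i\partial_t$, $g=u(t,0)$ and $h_j=\partial_xu_j(t,0)$. Then
$$Du=u_{xx}-u+2|u|^2u,\qquad \sum_jh_j=-N\gamma g,\qquad\gamma=m^*/m .$$
The quantities $M=\|u\|^2$ and $S=\|u\|_{H^1}^2-\|u\|_4^4-N\gamma|g|^2$ are conserved. The free soliton $\operatorname{sech}x$ has $M=2$ and $S=4/3$. Set
$$\nu=N(1-\gamma),\qquad R=2/\nu-1 .$$
The hypothesis of Theorem 1 is $R>0$, which implies $\gamma<1$. That of Theorem 2 is $R<0$. All solutions below obey a fixed $H^1$ bound, and constants may depend on $N$ and $\gamma$.

We write $F=O_*(\omega)$ if $\|F\|_{L^2(I)}\lesssim\sup_I\omega$ for all time intervals $I$ of length at most one. If $\omega$ varies by a bounded factor on such intervals, then $\int|F|\lesssim\int\omega+\sup\omega$ on any interval. We have
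$$h=O_*(\|u\|_{H^1(0,1)}),\qquad\|u_x\|_\infty=O_*(1).\tag{2.1}$$
Indeed, $u_j-u_k$ solves a Dirichlet problem. Its momentum identity, with a cut-off supported in $[0,1)$, bounds $h_j-h_k$, and the vertex condition bounds $\sum h_j$. The second estimate is the Strichartz inequality for the odd extensions of $u_j-u_k$ and $(\partial_x+\gamma)\sum u_j$. Identities involving $h$ are proved for data in the domain of $H$ and extended by density.

### 2.2. Jost functions

For $f\in L^2(\mathbb R^+)$ and $\operatorname{Re}p>0$, let $J=(b,a)$ solve
$$b'=pb-fa,\qquad a'=\bar fb,\qquad J(+\infty)=(0,1).$$
Since $(|J|^2)'=2\operatorname{Re}p\,|b|^2$, we have $|J|\le1$. Unless $x$ is displayed, $J$ is evaluated at $x=0$. The Volterra equations show that $J$ is holomorphic in $p$ and smooth in $f\in L^2$, and that
$$|a-1|\le\frac{\|f\|^2}{\operatorname{Re}p},\qquad\Big|b-\int_0^\infty e^{-px}f\Big|\le\frac{\|f\|^3}{(\operatorname{Re}p)^{3/2}}.\tag{2.2}$$
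For the free soliton on the line, $a(-\infty)$ equals $B(p)=(p-1)/(p+1)$.

Take $f=u_j(t)$; we often drop the index $j$. The time part of the Lax pair gives
$$DJ=\mathsf AJ,\qquad \mathsf A=\begin{pmatrix}\Omega+g\bar g&-P\\Q&-g\bar g\end{pmatrix},\tag{2.3}$$
where
$$\Omega=p^2-1,\qquad P=pg+h,\qquad Q=p\bar g-\bar h .$$
The propagator $T(t,s;p)$ of (2.3) is entire of order at most two in $p$, and unitary for $p\in i\mathbb R$. Let $\mathcal C=\{|\operatorname{Re}p|\le\frac12|\operatorname{Im}p|\}$.

**Lemma 2.1.** *Uniformly for $(t-s)\operatorname{Im}\Omega\ge0$:*

*(i) $\|T\|\le(C/d)^{C/|\operatorname{Re}p|}$ for bounded $p$, where $d=\min(|\operatorname{Re}p|,|\operatorname{Im}p|)$;*

*(ii) $\|T\|\le Ce^{C/|p|^2}$ for $p\in\mathcal C$.*

*Proof.* Since $T(t,s;-\bar p)=T(s,t;p)^*$, we may take $\operatorname{Re}p>0$. Variation of constants in the frame $(J,J^\perp/|J|^2)$ gives
$$\|T\|\lesssim|J(s)|^{-1}+|J(t)|^{-1}+\Big|\int_s^te^{-|\operatorname{Im}\Omega||\tau-s|}\|\mathsf A\||J|^{-2}d\tau\Big|.\tag{2.4}$$

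The function $-\log|a(q)|$ is nonnegative and superharmonic. Write its Riesz representation with the kernel
$$\frac1{2\operatorname{Re}\zeta}\log\Big|\frac{q+\bar\zeta}{q-\zeta}\Big|\lesssim\frac1{\operatorname{Re}q}\log\Big(2+\frac{\operatorname{Re}q}{|q-\zeta|}\Big),\qquad\operatorname{Re}\zeta\ge0 .$$
By (2.2) the representing measure has mass at most $\|u\|^2$. Take $\vartheta=c\operatorname{Re}p$ with $c$ small. By Jensen's inequality, the mean of $|a|^{-2\vartheta}$ on the disc $|q-p|<d/2$ is $O(1/d)$. On that disc $|J|$ varies by a bounded factor on unit time intervals, so (2.4) gives
$$\|T\|^\vartheta\lesssim|a(t)|^{-\vartheta}+\sum_{n\ge0}e^{-c\vartheta d^2n}|a(s\pm n)|^{-2\vartheta}.$$
The left side is subharmonic, and averaging proves (i).

On $\partial\mathcal C$ the bound (ii) follows from (i) for bounded $p$, and from (2.2) and (2.4) for large $p$. Now apply the Phragmén–Lindelöf principle to $e^{C'/p^2}T$ between $\partial\mathcal C$ and $i\mathbb R$. ∎

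### 2.3. Removal of a soliton

The next lemma is the classical Darboux transformation, with its boundary terms.

**Lemma 2.2.** *Let $a(z)=0$, with $z=k-i\beta$ and $k>0$. Let $\Pi(x)$ be the orthogonal projection onto $J(x,z)$, and put $w=f-2k\Pi_{12}$. Then*
$$J_f=\Big(\frac{p-z}{p+\bar z}(1-\Pi)+\Pi\Big)J_w,\qquad\int_0^r(|f|^2-|w|^2)=2k\Pi_{22}(r).\tag{2.5}$$
*In particular $\|f\|^2=\|w\|^2+2k$. If $f\in H^1$, then $w(0)=f(0)$ and*
$$\|f'\|^2-\|f\|_4^4=\|w'\|^2-\|w\|_4^4-2k|f(0)|^2-\tfrac23k^3+2k\beta^2 .$$

*Proof.* We have $\Pi(0)=\operatorname{diag}(1,0)$ and $\Pi(\infty)=\operatorname{diag}(0,1)$. The matrix $p+\bar z-2k\Pi$ intertwines the systems for $f$ and $w$. Indeed, the defect is independent of $p$ by the choice of $w$, and it annihilates $J(x,z)$ and $J(x,z)^\perp$, as one sees at $p=z$ and $p=-\bar z$. This gives the first formula.

Put $d=f-w$, $s=f+w$ and $y=k(1-2\Pi_{22})$. Then
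$$y^2+|d|^2=k^2,\qquad y'=-\operatorname{Re}\bar ds,\qquad d'=-i\beta d+ys.\tag{2.6}$$
The second relation is the mass identity. The difference of the energy densities is the derivative of
$$\tfrac12y|s|^2+\tfrac12k^2y-\tfrac16y^3+\operatorname{Re}(i\beta\bar ds)-\beta^2y.\qquad∎$$

### 2.4. Runaway sequences

**Lemma 2.3.** *Let $u^n\in\mathcal E$ satisfy $M[u^n]\to2$ and $\limsup S[u^n]\le4/3$, with vertex values tending to zero. Then $u^n\rightharpoonup0$. Along a subsequence, each $J^n_j$ tends to $(0,1)$ or to $(0,B)$ in $L^2_{loc}(i\mathbb R)$.*

*Proof.* Subtract $u^n(0)e^{-x}$ and extend each component by zero to $\mathbb R$. The minimal energy on the line is a negative multiple of the cube of the mass. Hence all components but one tend to zero. The remaining one is a minimizing sequence, so by [17] it approaches a soliton, whose center tends to $+\infty$. Thus $a_j^n$ tends locally uniformly to $a^\infty\in\{1,B\}$, and hence weakly on $i\mathbb R$. There we have $|J^n-(0,a^\infty)|^2\le2-2\operatorname{Re}a^n\overline{a^\infty}$. ∎

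## 3. Motion of a distant soliton

Fix a small $\varepsilon_0>0$ and assume
$$|M-2|\le\delta,\qquad S\le\tfrac43+\delta^2,\qquad0\le\delta\le\varepsilon_0.\tag{3.1}$$
We call $u(t)$ *distant* if $a_1$ has a zero $z=k-i\beta$ with $|z-1|\le\varepsilon_0$. Removing this zero from $u_1$, and keeping the other components, gives $w\in\mathcal E$. By Lemma 2.2,
$$\|w\|^2=M-2k,\qquad 2k\beta^2+\|w\|^2_{H^1}-(N\gamma+2k)|g|^2-\|w\|_4^4\le\delta^2+C(k-1)^2.\tag{3.2}$$
The Gagliardo–Nirenberg inequalities yield
$$\sigma:=|z-1|+\|w\|_{H^1}\lesssim\delta+\|w\|\lesssim\sqrt{\varepsilon_0}.\tag{3.3}$$
By (2.6) we have $\|u\|_{H^1(0,1)}\lesssim\sigma$, so $h=O_*(\sigma)$.

Put $\iota_1=1$ and $\iota_j=0$ for $j\geq2$. By (2.2) and (2.5), $z$ is simple and is the only zero in $\operatorname{Re}p\ge1/2$. In that region
$$r_j:=\frac{b_j}{a_j}=\frac{\iota_j\rho}{p-z}+f_j,\qquad f_j=O(\sigma),\qquad0\ne\rho=2\int_0^\infty e^{-x}w_1+O(\sigma\|w\|).$$
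Likewise $f_j(1)$ is a fixed bounded linear functional of $w$, up to $O(\sigma^2)$.

**Lemma 3.1.** *Let $\gamma<1$ and $\Theta_j=(1+R-2R\iota_jx)e^{-x}$. Then*
$$2\beta^2+c\|w-\rho\Theta\|^2_{H^1}\le2R|\rho|^2+C(\delta^2+\sigma^3).$$
*In particular $\sigma\lesssim|\rho|+\delta$.*

*Proof.* Let $\rho_0=2\int e^{-x}w_1$ and write $w_j=ge^{-x}+2\iota_j(\rho_0-g)xe^{-x}+w_j^\perp$. The three terms are orthogonal in $H^1$, and
$$\|w\|_{H^1}^2-(N\gamma+2)|g|^2=\nu|g-(1+R)\rho_0|^2+\|w^\perp\|_{H^1}^2-2R|\rho_0|^2 .$$
Insert this in (3.2). ∎

By (2.3), $Dr=(\Omega+2g\bar g)r-P-Qr^2$. Separating the polar parts gives
$$Dz=-Q_1(z)\rho,\qquad D\rho=\big(z^2-1+2g\bar g-\bar g\rho-2(Q_1f_1)(z)\big)\rho,\tag{3.4}$$
$$Df_j=\Omega f_j-P_j+\iota_j\rho(p+z)+C_j,\tag{3.5}$$
where
$$C_j=2g\bar gf_j-Q_jf_j^2-2\iota_j\rho\,\frac{(Q_1f_1)(p)-(Q_1f_1)(z)}{p-z}.$$
Set $\Phi=f_1(1)-(1+R)\sum_jf_j(1)$. Equation (3.5) at $p=1$ and the vertex condition give
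$$g-h_1=R(1+z)\rho+D\Phi+\text{cubic terms}.$$
Hence $Z=z-\rho\bar\Phi$ satisfies
$$\dot Z=-2iR|\rho|^2+O\big(|\rho|\sigma^2(1+|h|)\big),\qquad\dot\rho/\rho=2i(Z-1)+O\big(\sigma(\sigma+|h|)\big).\tag{3.6}$$
The remainders are smooth functions of $(\rho,z-1,f,g,h)$, affine in $(h,\bar h)$, and vanish to third and second order respectively. In particular $|\rho|$ varies by a bounded factor on unit intervals. With $y=-\operatorname{Im}Z$ and $\mathcal I=y^2-R|\rho|^2$ we get
$$\dot{\mathcal I}=O\big(|\rho|\sigma^2(\sigma+|h|)\big).\tag{3.7}$$

Now let $u(0)$ be an $\eta$-slow soliton. Then (3.1) holds with $\delta=Cv$. Continuity at the vertex shows that $u_1(0)$, extended by zero, lies within $O(\eta v)$ of a moving soliton in $L^2(\mathbb R)$. So $z(0)=1-iv/2+O(\eta v)$. The functional $\|f\|^2-2\operatorname{Re}z(f)$ is uniformly smooth near solitons in $L^2(\mathbb R)$. It is nonnegative by Lemma 2.2 and density, and it vanishes on solitons, so it is at most quadratic in the distance from them. Therefore
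$$\|w(0)\|+|\rho(0)|\lesssim\eta v,\qquad y(0)=\tfrac v2(1+O(\eta)),\qquad\mathcal I(0)=\tfrac{v^2}4(1+O(\eta)).\tag{3.8}$$

**Proposition 3.2.** *If $R>0$ and $\eta$ is small, then $|z-1|$ reaches $\varepsilon_0$ in finite time.*

*Proof.* Suppose not, and put $\omega=|\rho|+v\gtrsim\sigma$. Fix $c>0$ small in terms of $R$. As long as $y\ge c\omega$, (3.6) gives
$$\frac{d}{dt}\omega^3\ge|\rho|\omega^3\big(6c+O_*(\omega)\big).$$
Thus $\int_0^t|\rho|\omega^3\lesssim\omega(t)^3$, and (3.7) gives $y^2\ge R|\rho|^2+v^2/5-C\omega^3\ge4c^2\omega^2$. So $y\ge c\omega$ persists. Then $|\rho|$ grows exponentially, contradicting (3.3). ∎

*Proof of Theorem 2.* Let $\lambda=\sqrt{-R}$. Consider a time interval $[0,t]$ on which $u$ is distant, $\lambda|\rho|\le v$ and $\lambda\int_0^t|\rho|\le\pi$. The mass identity in (3.2), together with (3.3) and the real part of $\dot Z$, gives
$$\sigma(t)^2\lesssim v^2+\int_0^t|\rho|(1+|h|)\sigma^2 .$$
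By Gronwall's lemma $\sigma\lesssim v$, and then $\mathcal I=\frac{v^2}4(1+O(\eta))$ by (3.7).

Write $y+i\lambda|\rho|=\sqrt{\mathcal I}e^{i\theta}$. Since $\rho\ne0$, we have $0<\theta<\pi$. By (3.6), $\dot\theta=2\lambda|\rho|(1+O_*(v))$. Hence $\lambda|\rho|\le\frac34v$ and $\lambda\int_0^t|\rho|\le\frac34\pi$. All these bounds therefore hold for every $t\ge0$. This proves the first assertion and shows that $\rho\to0$.

At $p=z$, (2.5) reads $J_{u_1}=\Pi J_{w_1}$. Hence
$$\Pi_{22}(r)^{1/2}\le|J_{u_1}(r,z)|+C\sigma\lesssim e^{kr}|\rho|+v .$$
The second assertion follows from the mass identity in (2.5). ∎

From now on $R>0$.

## 4. Compactness lemma

Let $\mathcal Q_\pm=\{\operatorname{Re}p<0,\ \pm\operatorname{Im}p>0\}$. Note that $\operatorname{Im}\Omega<0$ in $\mathcal Q_+$ and $\operatorname{Im}\Omega>0$ in $\mathcal Q_-$.

**Definition 4.1.** A solution is *non-radiating* if every $J_j(\cdot,t)$ extends holomorphically to $\mathbb C\setminus(-\infty,0]$ and obeys in $\mathcal Q_\pm$ the bounds (i) and (ii) of Lemma 2.1, uniformly in $t\in\mathbb R$. It is *critical* if moreover $M=2$, $S\le4/3$, and $u(t)$ is distant for all $t\le0$.

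**Lemma 4.2.** *Let solutions $u^n$ satisfy (3.1) with $\delta_n\to0$, and let $t_n^-<0\le t_n^+$. Assume that $u^n$ is distant on $[t_n^-,0]$, and that*
$$\sigma^n(t_n^-)\to0,\qquad|z^n(0)-1|=\varepsilon_0,\qquad g^n(t_n^+)\to0 .$$
*Then a critical solution exists.*

*Proof.* Along a subsequence, $u^n$ converges locally uniformly, and weakly in $H^1$ at each time, to a solution $u$. By Lemma 3.1, $|\rho^n(0)|\gtrsim\varepsilon_0$. Hence $t_n^-\to-\infty$, and $|\rho^n|$ is bounded below on compact subsets of $(-\infty,0]$.

For large $p$, the ratio $r(x,p)$ is the only solution of $r'=pr-u-\bar ur^2$ with $|r|\le1$, so $r^n\to r$. By Vitali's theorem, for $t\le0$ the function $r_1$ has a pole at $\lim z^n(t)$. Thus $a_1$ vanishes there.

By (3.6), $\int_{-L}^0|\rho^n|^2\lesssim1+\delta_n^2L$. By Lemma 3.1, $a_1$ therefore has zeros arbitrarily close to $1$ at suitable times. Lemma 2.2 gives $M[u]\ge2$. So $u^n(t)\to u(t)$ in $L^2$, $M[u]=2$ and $S[u]\le4/3$. Since $u^n(t_n^+)\rightharpoonup0$ by Lemma 2.3, we also have $t_n^+\to+\infty$.

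Fix $t$ and an edge. Let $(0,a^\pm)$ be the limits of $J^n(t_n^\pm)$ given by Lemma 2.3, and put
$$F_n^\pm(p)=T^n(t,t_n^\pm;p)\,(0,a^\pm(p)),\qquad p\in\mathcal Q_\pm .$$
These functions are holomorphic and obey the bounds of Lemma 2.1. By unitarity, $F^\pm_n-J^n(t)\to0$ in $L^2_{loc}(\pm i\mathbb R^+)$. Also $J^n(t)\to J(t)$ boundedly in $\operatorname{Re}p>0$. By Cauchy's formula on rectangles crossing the axis, any limit of $F_n^\pm$ continues $J(t)$ to $\mathcal Q_\pm$. ∎

## 5. The soliton with zero speed

Put $\mu=2z\rho$ and
$$\varphi_j=f_j-\frac\mu{\nu(p+1)}+\frac{\iota_j\rho}{p+z},\qquad G_0=g-\frac\mu\nu,\qquad G_j=h_j+\frac\mu\nu-\iota_j\mu .$$
Then (3.5) and the vertex condition become
$$D\varphi_j=\Omega\varphi_j-(pG_0+G_j)+F_j,\qquad\sum_{j\ge1}G_j=-N\gamma G_0,\tag{5.1}$$
$$F_j=C_j-\frac{D\mu}{\nu(p+1)}+\iota_j(D+1-z^2)\frac\rho{p+z}.$$
In $F_j$ the derivatives are replaced by the right sides of (3.4). If $p\varphi_j\to G_0$ as $p\to+\infty$, a direct calculation gives
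$$pF_j\to g^2\bar g-D\mu/\nu,\qquad\text{independently of }j.\tag{5.2}$$
Let $\mathfrak B$ be the space of holomorphic functions on $\operatorname{Re}p>0$ with norm $\sup|(p+1)\varphi|$. The unknowns are $X=(\rho,z-1)$ and $Y=(\varphi,G)\in\mathfrak B^N\times\mathbb C^{N+1}$.

### 5.1. The formal solution

The Borel transform of $f=\sum_{n\ge1}f_nt^{-n}$ is
$$\hat f(\xi)=\sum_{n\geq1}(-i)^nf_n\frac{\xi^{n-1}}{(n-1)!}.$$
It turns $D$ into multiplication by $\xi$, and products into convolutions. Let $\xi_1=(1-\gamma^2)/2$. We call $f$ *summable* if $\hat f$ is holomorphic off $\{\xi\in\mathbb R:|\xi|\ge\xi_1\}$ and grows at most exponentially in closed non-real sectors. For $-\pi<\theta<0$ its sum is
$$\mathcal S_\theta f(t)=\int_0^{e^{i\theta}\infty}e^{i\xi t}\hat f(\xi)\,d\xi .$$
This has asymptotic expansion $f$ as $t\to-\infty$ and does not depend on $\theta$ for real $t\ll0$. The function $\mathcal Sf:=\mathcal S_{-\pi/2}f$ is holomorphic and bounded in a left half-plane. Summation commutes with products, derivatives, primitives and substitution into convergent power series [16].

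**Lemma 5.1.** *Let $c_0=1/(2\sqrt R)$. The system (3.4), (5.1) has a summable formal solution with*
$$\rho=-c_0/t+O(t^{-2}),\qquad z=1+i/(2t)+O(t^{-2}),\qquad Y=O(t^{-2}),$$
*whose complex conjugates are given by*
$$\bar\rho(t)=-\rho(-t),\qquad\bar z(t)=z(-t),\qquad\bar G(t)=-G(-t).\tag{5.3}$$

*Proof.* We first take (5.3) as the definition of the barred variables. With $\zeta=\sqrt{1+\xi}$, the Borel transform of (5.1) is equivalent to
$$\hat G_0=\frac{\sum_j\hat F_j(\zeta)}{N(\zeta-\gamma)},\qquad\hat G_j=\hat F_j(\zeta)-\zeta\hat G_0,\qquad\hat\varphi_j=\frac1{p+\zeta}\Big(\hat G_0-\frac{\hat F_j(p)-\hat F_j(\zeta)}{p-\zeta}\Big).$$
Write this as $Y=\mathcal M(D)F$. For each small $\tau>0$, the operator $\mathcal M(\xi)$ is holomorphic and bounded on
$$\Sigma_\tau=\{|\xi|<\xi_1\}\cup\{\tau<|\arg\xi|<\pi-\tau\}.$$
Write (3.4) as $\dot X=\mathcal P$. Both $\mathcal P$ and $F$ are holomorphic in the barred and unbarred variables and vanish to second order. For $Y=0$ the quadratic part of (3.4) is $\dot\rho=2i(z-1)\rho$, $\dot z=-2iR\rho\bar\rho$, which the stated leading terms solve.

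At order $n\ge2$, $Y_n$ is determined by lower order terms. The expressions
$$(1-n)\rho_n+2ic_0z_n,\qquad2iRc_0(1-(-1)^n)\rho_n+nz_n$$
are then prescribed. The determinant $1-(-1)^n-n(n-1)$ does not vanish, so there is a unique formal solution. Conjugation followed by the reflection in (5.3) preserves the problem. By uniqueness, the barred variables are the complex conjugates.

To prove summability, subtract the truncation of order $n+2$. Seek the remainder among functions holomorphic on $\Sigma_\tau$, with norm
$$\|f\|=\sup_{\text{rays in }\Sigma_\tau}\int|\hat f(\xi)|(1+|\xi|^{-n})e^{-A|\xi|}|d\xi| .$$
Fubini's theorem gives
$$\|f\tilde f\|+\|D^{-1}(f\tilde f)\|\le2\|f\|\|\tilde f\|,\qquad\|t^{-1}f\|+\|D^{-1}t^{-1}f\|\le\Big(\frac1n+\frac2A\Big)\|f\| .$$
The norm of the truncation error tends to zero as $A\to\infty$. Choose $n$ large and then $A$ large. The equations $X=\partial_t^{-1}\mathcal P$, $Y=\mathcal M(D)F$ define a contraction on a small ball of remainders. By formal uniqueness, the fixed point is the Borel transform of the remainder of the series. ∎

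### 5.2. Uniqueness

**Proposition 5.2.** *Let $u$ be critical. After a phase rotation and a time translation, $(X,Y)$ equals the sum of the series of Lemma 5.1 for $t\ll0$. Moreover $|J|=1$ on $i\mathbb R\setminus\{0\}$, and*
$$a_j=\Big(\frac{p-z}{p+1}\Big)^{\iota_j}\exp\Big(i\int_{-\infty}^t(Q_jf_j+\iota_j\bar g\rho-g\bar g)\Big).\tag{5.4}$$

*Proof. Step 1: leading order.* Here $\sigma\lesssim|\rho|$. By (3.6), $\rho\in L^2(-\infty,0)$. So $\rho\to0$ as $t\to-\infty$, and $y\asymp\int_{-\infty}^t|\rho|^2$. As $y>0$, the second equation in (3.6) gives $|\rho(s)|\lesssim|\rho(t)|$ for $s\le t$. By (3.7),
$$|\mathcal I|\lesssim\int_{-\infty}^t|\rho|^4\lesssim|\rho|^2y\lesssim|\rho|^3 .$$
Hence $y=\sqrt R|\rho|+O(|\rho|^2)$ and $\frac d{dt}|\rho|^{-1}=-2\sqrt R+O_*(|\rho|)$. Also $\frac d{dt}\arg\rho=O_*(|\rho|^2)$, because $k-1=O(\sigma^2)$. After a rotation,
$$\rho=-\frac{c_0}t+O\Big(\frac{\log|t|}{t^2}\Big),\qquad z=1+\frac i{2t}+O\Big(\frac{\log|t|}{t^2}\Big).$$
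Lemma 3.1 now gives $\|w-\rho\Theta\|_{H^1}\lesssim|t|^{-3/2}$. Using (3.5) at $p=1$ to express $h_j$, we obtain for bounded $p$
$$P_j=c_j(p)/t+O_*(|t|^{-3/2})+\partial_tO(|t|^{-3/2}).\tag{5.5}$$

*Step 2: uniform bounds.* We have $(D-\Omega)b=g\bar gb-Pa$. On $\partial\mathcal C$ we have $|\operatorname{Im}\Omega|\asymp|p|^2$, and $J$ is bounded in time. So Duhamel's formula, taken in the decaying direction, gives
$$|pb|\lesssim e^{C/|p|^2}|t|^{-1}\qquad(t\le-1).\tag{5.6}$$
By Phragmén–Lindelöf this holds throughout $\mathcal C$.

For almost every $p\in[-2i,2i]$, Lemma 2.3 gives $b\to0$ along a sequence $t_n\to-\infty$. For such $p$ we have $|\Omega|\ge1$ and $\dot a=O_*(1/|t|)$. Apply Duhamel's formula from $t_n$, and integrate by parts the first and last terms of (5.5). This gives $|b|\lesssim|t|^{-1/2}$.

Therefore $\|b\|_{\mathfrak B}\lesssim|t|^{-1/2}$. Since $a_j\to B^{\iota_j}$ pointwise, the second row of (2.3) gives $\sup_{\operatorname{Re}p>0}|a_j-B^{\iota_j}|\lesssim|t|^{-1/2}$. It follows that
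$$\|f_j\|_{\mathfrak B}\lesssim|t|^{-1/2}\qquad(t\ll0).$$
The same row gives (5.4), and unitarity gives $|J|=1$ on the axis.

*Step 3: an equation on the graph.* Integration by parts gives
$$pb-ga=\int_0^\infty e^{-px}(u_xa+|u|^2b)\,dx=O\Big(\frac{1+\|u_x\|_\infty}{\operatorname{Re}p}\Big).$$
By (5.6) the left side is bounded in $\mathcal C\cap\{|p|\ge1\}$. Apply Phragmén–Lindelöf between a left edge of $\mathcal C$ and a ray just to the right of $i\mathbb R$. On $i\mathbb R$ this bounds $pb-ga$ by $C(1+\|u_x\|_\infty)|p|^{-3/4}$.

Hence $\varphi_j$ and $p\varphi_j-G_0$ belong to the Hardy space $H^2$. Equivalently, $\varphi$ is the Laplace transform of some $\check\varphi\in\mathcal E$ with vertex value $G_0$. Put $\|\varphi\|_1=\|\check\varphi\|_{H^1}$. By (2.1), $\|\varphi\|_1=O_*(1)$.

Plancherel's theorem gives
$$\|(p+1)f\tilde f\|_1\lesssim\|f\|_{\mathfrak B}\|\tilde f\|_1+\|f\|_1\min(\|\tilde f\|_{\mathfrak B},\|\tilde f\|_1).\tag{5.7}$$
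With (5.2), this shows that $\check F\in\mathcal E$ and
$$\|F\|_1\lesssim(|t|^{-1}+|h|)(|t|^{-1}+|t|^{-1/2}\|\varphi\|_1).$$
Let $H$ now have strength $-N\gamma$. Equation (5.1) is $D\check\varphi=-(H+1)\check\varphi+\check F$, tested against those finite sums of exponentials that satisfy the vertex conditions. These form a core for $H$. Since $\check\varphi\to0$ in $L^2$ as $t\to-\infty$, Duhamel's formula holds from $-\infty$. Comparing Laplace transforms shows that $G_j=\partial_x\check\varphi_j(0)$. The trace argument of Section 2.1 then gives
$$\|\varphi(t)\|_1+\|G\|_{L^2(t-1,t)}\lesssim\int_{-\infty}^t\|F\|_1.\tag{5.8}$$
Using this twice yields $\|\varphi\|_1\lesssim1/|t|$.

The Borel sum $(X^*,Y^*)$ satisfies the same bounds, because (5.1) gives $\varphi^*=G^*_0/p+O(t^{-2}p^{-2})$ for large $p$. So (5.8) also holds for the difference of the two solutions, which we denote by $\Delta$.

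*Step 4: contraction.* Put $\ell=\log(\rho/\rho^*)$ and, for $L$ large,
$$\mathcal N_s=\sup_{t\le-L}|t|^s(|\ell|+|t||\Delta z|).$$
By Step 1, $\mathcal N_{3/4}<\infty$. Write $\Delta(Qf^2)=\Delta Q\,f^{*2}+Q(2f^*+\Delta f)\Delta f$, and treat the other terms of $F$ likewise. Then (5.7) gives
$$\|\Delta F\|_1\lesssim(|t|^{-1}+|h|)\big(|\Delta X|+|t|^{-1/2}\|\Delta\varphi\|_1\big)+t^{-2}|\Delta G| .$$
The terms in $\Delta\varphi$ and $\Delta G$ are absorbed in (5.8). Hence $\|\Delta\varphi\|_1\lesssim\mathcal N_s|t|^{-s-1}$ and $\Delta G=O_*(\mathcal N_s|t|^{-s-1})$. With $\ell_1=2i\Delta Z$, (3.6) becomes
$$\dot\ell=\ell_1+O_*(\mathcal N_s|t|^{-s-2}),\qquad\dot\ell_1=2t^{-2}\operatorname{Re}\ell+O_*(\mathcal N_s|t|^{-s-3}\log|t|).$$
The homogeneous solutions are $\ell=t^{-1},\,t^2,\,i,\,it$. Since $\ell\to0$, there is a real $c$ with
$$|\ell-c/t|+|t||\ell_1+c/t^2|\lesssim\mathcal N_s|t|^{-s-1}\log|t| .$$
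Take $s=3/4$. A time translation makes $c=0$, and then $\mathcal N_{3/2}<\infty$. Taking $s=3/2$ gives $\mathcal N_{3/2}\lesssim L^{-1/2}\mathcal N_{3/2}$. Thus $\mathcal N_{3/2}=0$. ∎

## 6. Nonexistence of critical solutions

### 6.1. The Stokes function

This subsection concerns only the formal solution. Its leading terms are $g=g_1/t+\dots$ and $h_j=q_jg_1/t+\dots$, where
$$g_1\ne0,\qquad q_1=\nu-1\in(-1,1),\qquad q_j=-1\quad(j\ge2).$$
On each edge, and for $p\ne\pm1$, define series $s,\lambda=O(1/t)$ and $\mathsf e=e^{-2\lambda}$ by
$$(D+\Omega)s=Q-2g\bar gs+Ps^2,\qquad D\lambda=g\bar g-Ps.\tag{6.1}$$
Let $\xi_0\le\infty$ be maximal such that $\hat g$ and all $\hat h_j$ are holomorphic in
$$\mathcal D=\mathbb C\setminus\{\xi\in\mathbb R:|\xi|\ge\xi_0\}.$$
By (5.3), the same holds for the barred series. In the Borel plane (6.1) is a Volterra system. So $\hat s$ and $\hat\lambda$ are holomorphic in $\mathcal D$ minus the ray $-[1,\infty)\Omega$, and depend holomorphically on $p$. Hence
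$$K_j(p)=\widehat{P_j\mathsf e_j}\,\big|_{\xi=\Omega(p)}$$
is holomorphic wherever $\Omega(p)\in\mathcal D\setminus\{0\}$.

**Lemma 6.1.** *Some $K_j$ has no holomorphic continuation from $\mathcal Q_+$ across some point of $(-\infty,-1)$.*

*Proof.* For $\operatorname{Re}p>0$, the Riccati equations for $r$ and $s$ give
$$(D-\Omega)\frac{r\mathsf e}{1-rs}=-P\mathsf e .$$
For non-real $\Omega$, the Borel transform of the fraction is holomorphic at $\xi=\Omega$. Hence $K_j=0$ in the right half-plane.

Near $p=-1$ we have $s_2(p)=-\overline{r_2(-\bar p)}$, which has no pole. So $K_2(p)\to2ig_1\ne0$ as $p\to-1$. If $\xi_0$ were infinite, $K_2$ would be holomorphic on the connected set $\mathbb C\setminus\{\pm1\}$, which is impossible. Thus $\xi_0<\infty$.

Suppose that every $K_j$ continues across $-\sqrt{1+\xi_0}$. Let $\mathcal U$ be a small disc about $\xi_0$. Let $[f]$ be the class of $\hat f|_{\mathcal U\cap\mathcal D}$ modulo functions holomorphic in $\mathcal U$. For series depending on $p$ near $\pm\sqrt{1+\xi_0}$, holomorphy is understood jointly in $(p,\xi)$.

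Fix $\xi_*\in\mathcal U$ with $\xi_*<\xi_0$. Let $\mathcal V_n$ denote any operator
$$\phi\mapsto\int_{\xi_*}^\xi k(\xi,\xi')\phi(\xi')\,d\xi'$$
whose kernel is holomorphic and divisible by $(\xi-\xi')^{n-1}$. These operators act on classes, $\mathcal V_n\mathcal V_{n'}=\mathcal V_{n+n'}$, and $1+\mathcal V_1$ is invertible. The commutator of $\mathcal V_n$ with a holomorphic function of $\xi$ is a $\mathcal V_{n+1}$. A series $O(t^{-n})$ acts by convolution as a $\mathcal V_n$. Splitting the convolution integral near its two endpoints gives $[f\tilde f]=f[\tilde f]+\tilde f[f]$.

Put $U=([g],[h])$ and $U'=([\bar g],[\bar h])$. From (6.1),
$$[s]=\frac{[Q]}{\xi+\Omega}+\mathcal V_2(U,U'),\qquad\xi[\lambda]=g[\bar g]-P[s]+\mathcal V_1U,\qquad[P\mathsf e]=\mathsf e[P]-2P\mathsf e[\lambda].$$
Now substitute $p=\pm\sqrt{1+\xi}$. For both signs $[P\mathsf e]$ becomes the class of $K_j$, which is zero. Thus
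$$p[g]+[h_j]+\mathcal V_1U_j=\frac{g_1^2}{t^2\xi^2}\Big(2\xi(p+q_j)[\bar g]-(p+q_j)^2(p[\bar g]-[\bar h_j])\Big)+\mathcal V_3U_j'.$$
Separating the parts odd and even in $p$, and solving for $U_j$, we find
$$U_j=\Big(\frac{g_1^2}{t^2\xi^2}(\xi+W_j)+\mathcal V_3\Big)U_j',\qquad W_j=\begin{pmatrix}-1-q_j^2&2q_j\\-2q_j&1+q_j^2\end{pmatrix}.\tag{6.2}$$
Write the $N$ vertex conditions as $VU=0$, with $V:\mathbb C^{2N}\to\mathbb C^N$, and let $W=\bigoplus W_j$. Apply $V$ to (6.2) and differentiate twice in $\xi$. This gives
$$VU'=0,\qquad(VW+\mathcal V_1)U'=0 .$$

We claim that the square matrix formed by $V$ and $VW$ is invertible. Suppose that $(x,x_j)_j$ and its image $(y,y_j)_j$ under $W$ both satisfy the vertex conditions. For $j\ge2$ we have $y_j=-y=2(x+x_j)$. Since $\sum q_j=-N\gamma$, it follows that $y_1=q_1y$, that is,
$$(1-q_1^2)(x_1-q_1x)=0 .$$
So $x_1=q_1x$. Then $\sum_{j\ge2}(x+x_j)=0$, and hence $y=0$. On the first edge $y=(q_1^2-1)x$. So $x=0$ and all $x_j=0$, which proves the claim.

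Therefore $U'=0$, and $U=0$ by (6.2). The barred and unbarred Borel transforms are thus holomorphic at $\xi_0$, and by (5.3) also at $-\xi_0$. This contradicts the maximality of $\xi_0$. ∎

### 6.2. Return to infinity

Let $u$ be critical and normalized as in Proposition 5.2. For $\operatorname{Re}p<0$ define, on each edge,
$$J^\sharp=(a^\sharp,b^\sharp)=\big(\overline{a(-\bar p)},\,-\overline{b(-\bar p)}\big).$$
Then $e^{i\Omega t}J^\sharp$ solves (2.3). Also $a^\sharp a-b^\sharp b=1$, since this holds on $i\mathbb R$. Consequently
$$(D-\Omega)\frac b{a^\sharp}=-\frac P{(a^\sharp)^2},\qquad(D-\Omega)\frac a{b^\sharp}=-\frac Q{(b^\sharp)^2}.\tag{6.3}$$
By (5.4), $J^\sharp$ is a Borel sum for $t\ll0$. Put $\varkappa=B(-p)^{2\iota_j}$. Comparing the equations for $J^\sharp$ with (6.1) gives $b^\sharp/a^\sharp=\mathcal Ss$ and $\varkappa/(a^\sharp)^2=\mathcal S\mathsf e$.

**Lemma 6.2.** *Let $p\in\mathcal Q_\pm$ and $\theta\in(-\pi,0)$. If $p\in\mathcal Q_+$, assume $\theta>\arg\Omega\in(-\pi,0)$. Then, for $t\ll0$,*
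$$\varkappa\frac b{a^\sharp}=\int_0^{e^{i\theta}\infty}e^{i\xi t}\,\frac{\widehat{P\mathsf e}(\xi)}{\Omega-\xi}\,d\xi.\tag{6.4}$$

*Proof.* By (6.3), the two sides differ by $C(p)e^{i\Omega t}$, with $C$ holomorphic. In $\mathcal Q_-$ both sides are bounded as $t\to-\infty$, so $C=0$.

In $\mathcal Q_+$, near the segment $[2i,3i]$, both sides are $O(1/|t|)$ uniformly, by (5.6). Taking $t=1/\operatorname{Im}\Omega$ shows that $C\to0$ on that segment. So $C=0$ on the connected set $\{p\in\mathcal Q_+:\arg\Omega<\theta\}$. ∎

**Lemma 6.3.** *A critical solution is distant for all large positive times.*

*Proof.* We work on the first edge, near $p=-1$, where $\Omega$ is a local coordinate. There $b^\sharp=-\bar\rho/2+O(t^{-2})$ and $Q=-2\bar\rho+O(t^{-2})$ at $p=-1$. Hence, for $t\ll0$,
$$Q/(b^\sharp)^2=A_1(p)t+A_0(p)+\mathcal S\Gamma,\qquad A_1(-1)\ne0,$$
where $\Gamma$ is summable and everything is holomorphic near $p=-1$.

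By (6.4) and $a=(1+bb^\sharp)/a^\sharp$, the function $a/b^\sharp$ is the sum in the direction $\theta$ of a formal Laurent series. That series is the unique formal solution of (6.3). Thus
$$\frac a{b^\sharp}=\frac{A_1t+A_0}\Omega-\frac{iA_1}{\Omega^2}+\int_0^{e^{i\theta}\infty}e^{i\xi t}\frac{\hat\Gamma(\xi)}{\Omega-\xi}\,d\xi .$$
Rotate the path to $\theta=-\pi/2$, adding a residue if necessary. By (6.3), the resulting formula holds at one time $t_0$ for all non-real $p$ near $-1$. The last term is $O(|\log|\Omega||)$ and has a bounded jump across the real axis. So the distributional jump of $a/b^\sharp$ at time $t_0$ is
$$\Lambda=c\,\delta_0'(\Omega)+\text{a finite measure},\qquad c\ne0 .$$

Now $J=(a/b^\sharp)J^\sharp-(1/b^\sharp,0)$, and the propagator is entire. Hence, for every $t$, the jump of $J(t)$ is $e^{i\Omega(t-t_0)}\Lambda J^\sharp(t)$. Test it against a fixed cut-off equal to one near $\Omega=0$. Since $J^\sharp$ is holomorphic and bounded by one, the result is
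$$-ict\,J^\sharp(-1,t)+O(1).$$
On the other hand, Definition 4.1 gives $|J|\le C|\operatorname{Im}p|^{-C}$ near $-1$, uniformly in $t$. So the jumps form a bounded family of distributions.

We conclude that $J^\sharp(-1,t)=O(1/t)$, and in particular $a_1(1,t)\to0$ as $t\to+\infty$. By (2.2), no limit of $a_1(\cdot,t)$ vanishes identically. By Hurwitz's theorem, $a_1(\cdot,t)$ has a zero tending to $1$. ∎

**Proposition 6.4.** *There is no critical solution.*

*Proof.* Suppose that $u$ is critical, and fix $p_0<-1$. By Lemma 6.3, the solution $\overline{u(L-t)}$ is critical for large $L$. Apply Proposition 5.2 to it. For $p$ near $p_0$, the function $P/(a^\sharp)^2$ of $u$ then extends boundedly and holomorphically to a right half-plane in $t$.

For $p\in\mathcal Q_+$ near $p_0$, the function $b/a^\sharp$ is bounded as $t\to+\infty$. So (6.3) gives, for large $t$,
$$\frac b{a^\sharp}(t)=i\int_t^\infty e^{i\Omega(t-\tau)}\frac P{(a^\sharp)^2}(\tau)\,d\tau .$$
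Rotate the path to $t+e^{-i\pi/4}\mathbb R^+$. Since $\Omega(p_0)>0$, the new integral is holomorphic near $p_0$. Hence $J$ continues from $\mathcal Q_+$ across $p_0$, at one time and therefore at all times.

Rotating the path in (6.4) gives, for $p\in\mathcal Q_+$ near $p_0$,
$$\varkappa\frac b{a^\sharp}-\int_0^{-i\infty}e^{i\xi t}\frac{\widehat{P\mathsf e}(\xi)}{\Omega-\xi}\,d\xi=2\pi i\,e^{i\Omega t}K_j(p).$$
By (6.3), this holds at one time $t\ll0$ for all such $p$. The left side continues across $p_0$. Since $j$ and $p_0$ are arbitrary, this contradicts Lemma 6.1. ∎

## 7. Capture

*Proof of Theorem 1.* We first claim that there is $\eta_0>0$ such that every $\eta_0$-slow soliton satisfies
$$|g(t)|\ge\eta_0\quad\text{for all large }t.\tag{7.1}$$
Otherwise there are $\frac1n$-slow solitons $u^n$ with $|g^n|<1/n$ at arbitrarily late times. By Proposition 3.2 we may move the origin of time to the first instant at which $|z^n-1|=\varepsilon_0$. By (3.3) and (3.8), Lemma 4.2 applies and produces a critical solution. This contradicts Proposition 6.4.

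We return to the original variables. The $N$-tail state of mass $m_0$ in [1] has energy
$$e(m_0)=-\frac N{192}\Big(\big(m^*+\tfrac2Nm_0\big)^3-(m^*)^3\Big).$$
By [1, Theorems 1 and 2, Remark 4.1], it minimizes $E$ at mass $m_0$ whenever its frequency $(m_0+2|\alpha|)^2/4N^2$ exceeds the soliton frequency $m_0^2/16$. This condition is $m_0<m^{**}$.

Suppose that the theorem fails for some $\varepsilon$. Then there are $\frac1n$-slow solitons $\Psi^n$ and times $t_n$ at which (7.1) holds and
$$\|\Psi^n(t_n)\|^2_{B(n)}\le m-m^*-\varepsilon .$$
Let $\Psi^\infty$ be a weak $H^1$ limit of $\Psi^n(t_n)$, and let $m_0$ be its mass. Then $0<m_0<m-m^*$.

The difference $\Psi^n(t_n)-\Psi^\infty$ has mass tending to $m-m_0$ and vertex value tending to zero. As in Lemma 2.3, its energy is at least $-(m-m_0)^3/96-o(1)$. The Brezis–Lieb lemma therefore gives
$$\chi(m_0):=e(m_0)+\frac{m^3-(m-m_0)^3}{96}\le0 .$$
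But $\chi$ is strictly concave on $[0,m]$ and $\chi(0)=0$. Moreover $\chi(m-m^*)\ge0$, by the convexity of the cube and $2/N\le1$. Hence $\chi(m_0)>0$, a contradiction. ∎
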